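# Virtual classes and Riemann–Roch for all dg-manifolds of finite amplitude

Claude

*Autonomous unpublished manuscript*

## Introduction

**(0.1)** A moduli space whose deformation complex has cohomology in two degrees carries a virtual fundamental class [BF], [LT]. Ciocan-Fontanine and Kapranov [CK2] recovered this class from the structure sheaf of a dg-manifold $X$, as Kontsevich [K] had proposed. They assumed that the tangent complex $\mathbf t$ has cohomology in degrees 0 and 1 only. If $r$ is the virtual dimension, they showed that $[\underline H(\mathcal O_X^\bullet)]$ lies in the step $F_r$ of the dimension filtration on K-theory, that its leading term is the virtual class, and that dg-vector bundles satisfy a Riemann–Roch formula. See also [FG].

The formula has since been extended to almost perfect obstruction theories [Sa] and to quasi-smooth derived Artin stacks [Kh], still without higher obstructions. For three-term complexes there are the classes of [BJ] and [OT], which require a $(-2)$-shifted symplectic form.

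**(0.2)** When higher obstructions are present, [CK2, (0.3)] proposes to look for a class on $\operatorname{Spec}\underline H^{\rm even}(\mathcal O_X^\bullet)$, treating the odd cohomology as a coherent sheaf. This presupposes that the cohomology is finitely generated. We will see that this is a severe restriction, which fails already for a Quot scheme of two points on $\mathbb P^3$ (5.4). Nor can a deformation invariant class exist on $\pi_0(X)$ itself (5.1).

Our purpose is to construct the virtual class and prove Riemann–Roch with no assumption on the cohomology of $\mathcal O_X^\bullet$. Let $X$ be any quasiprojective complex dg-manifold whose tangent complex has bounded cohomology, so that $r$ and $\operatorname{Td}(\mathbf t)$ are defined. We attach to $X$ a locally compact cone $\mathcal K$ over $\pi_0(X)$ and a class
$$[X]^{\rm vir}\in H^{BM}_{2r}(\mathcal K;\mathbb Z).$$
The group and the class are independent of choices and invariant under quasiisomorphisms. The class is deformation invariant. For a $[0,1]$-manifold we have $\mathcal K=\pi_0(X)$ and obtain the usual class. This is Theorem 2.3.1.

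**(0.3)** A finitely generated dg-vector bundle $E$ has a *symbol* $\widehat E$, a 2-periodic complex of vector bundles on $\mathcal K$. Let $\Pi$ be the spectrum of any graded subalgebra of finite type in $\underline H^{\rm even}(\mathcal O_X^\bullet)$, for instance $\Pi=\pi_0(X)$. There is a natural map $p:\mathcal K\to\Pi$.

We prove that $\underline H(E)$ is coherent on $\Pi$ exactly when $p$ is proper on the support of the symbol (Theorem 3.3.1). Whenever this is so, that is, whenever the class $[\underline H(E)]$ is defined, we prove (Theorem 4.3.1) that
$$[\underline H(E)]\in F_rK_\circ(\Pi),\qquad \tau_\Pi[\underline H(E)]=p_*\big(\operatorname{ch}(\widehat E)\operatorname{Td}(\mathbf t)\cap[X]^{\rm vir}\big).$$
This removes the $[0,1]$ hypothesis from Theorems 3.3, 4.4.1 and 4.5.1 of [CK2]. The first assertion is integral and algebraic. The second is an identity in rational Borel–Moore homology. The cone $\mathcal K$ is cut out partly by non-holomorphic equations, and we do not construct a Chow-valued class in general.

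**(0.4)** Several ideas are borrowed. The gauge condition defining $\mathcal K$ is Kuranishi's [Ku]. Non-holomorphic modifications of derived schemes were used in [BJ]. In amplitude $[0,2]$ one can also pass to the $(-2)$-shifted cotangent bundle and apply [OT], as in [PU]; we do not compare the two constructions. The spectral sequence of (3.2) is a version for modules of Halperin's odd spectral sequence [H], and Theorem 3.3.1 is modelled on his criterion for finiteness of the cohomology of a Sullivan algebra. Maps to 2-periodic fields serve as points of Noetherian dg-algebras in [M], where it is also noted that finitely presented dg-algebras need not be Noetherian.

**(0.5)** In §1 we introduce the cone $\mathcal K$, and in §2 we construct the virtual class. The finiteness criterion is proved in §3 and the Riemann–Roch theorem in §4. Examples and counterexamples are collected in §5.

## 1. The Kuranishi cone of a dg-manifold

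**(1.1) Notation.** We work over $\mathbb C$ and use the terminology of [CK1–2]. All dg-manifolds are quasiprojective, and points are closed points. Put $B=\pi_0(X)$, $A=\mathcal O_X^\bullet$ and $A_i=\mathcal O_X^{-i}$. Degrees in algebras and modules are homological from now on. We write $A(x)$ for the fibre of $A$ at $x\in X^0$.

For $i\ge1$ let $V_i$ be the bundle of indecomposables of $A_i$, and put $\mathbf t^i=V_i^*$, $\mathbf t^0=T_{X^0}$. Over $B$ these bundles form the tangent complex $(\mathbf t,\partial)$. For $x\in B$, let $h^i(x)$ be the dimension of its $i$th cohomology at $x$, and $\rho_i(x)$ the rank of $\partial:\mathbf t^i_x\to\mathbf t^{i+1}_x$.

We always assume that $X$ has *finite amplitude*: $h^i=0$ for all $i>n$, for some $n$. We take $r=\sum(-1)^ih^i$ to be constant. For $i\ge n$ we have $\rho_i+\rho_{i+1}=\operatorname{rk}\mathbf t^{i+1}$, so $\rho_i$ is locally constant by semicontinuity. With $\rho_{-1}=0$ we also have
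$$h^{2i}-h^{2i+1}=\operatorname{rk}\mathbf t^{2i}-\operatorname{rk}\mathbf t^{2i+1}+\rho_{2i+1}-\rho_{2i-1}.$$
A closed subset $Y\subset B$ is *balanced* if all $h^{2i}-h^{2i+1}$, or equivalently all $\rho_{2i-1}$, are locally constant on $Y$.

A morphism $\widetilde X\to X$ is *smooth* if $\widetilde X^0\to X^0$ is smooth and $\widetilde A$ is locally a free graded algebra over the pullback of $A$. We use two facts from [CK1, §2]. A morphism is a quasiisomorphism if and only if it induces an isomorphism on $\pi_0$ and on the tangent cohomology at every point (the Whitehead theorem). Every morphism is a quasiisomorphism followed by a smooth morphism.

**(1.2) Two lemmas on dg-algebras.** The first is a standard splitting, cf. [FHT, §14].

**(1.2.1) Lemma.** *Let $A=\operatorname{Sym}_{A_0}(V)$ be a dg-algebra, with $V_i$ finitely generated projective, $i\ge1$. Let $W\subset A_{\ge2}$ be a graded submodule such that $(w,w')\mapsto w+dw'$ is a split injection of $W\oplus W$ into the indecomposables. Then $A=A'\otimes\operatorname{Sym}(W\oplus dW)$ for a dg-subalgebra $A'\cong A/(W,dW)$. The inclusion $A'\subset A$ is a quasiisomorphism.*

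**Proof.** The algebra $C=\operatorname{Sym}(W\oplus dW)$ is quasiisomorphic to $A_0$. As a graded $C$-module, $A$ is projective and bounded below. Hence the surjection $A\to A\otimes_CA_0=A/(W,dW)$ is a quasiisomorphism. Its target is free on projective generators, so it has a dg-algebra section. Let $A'$ be the image. The map $A'\otimes C\to A$ is bijective on indecomposables, hence bijective. ∎

Such an algebra is *minimal* if $A_0=\mathbb C$ and $dV\subset\operatorname{Sym}^{\ge2}V$. Let $L=\mathbb C[u,u^{-1}]$, with $\deg u=2$ and zero differential.

**(1.2.2) Lemma.** *Let $A'$ be minimal and let $\varphi:A'\to L$ be a dg-algebra map other than the augmentation. Then $N\otimes^{\mathbf L}_{A'}L=0$ for every dg-module $N$ with finite-dimensional total cohomology.*

**Proof.** By truncation we reduce to $N=\mathbb C$. We use Sullivan's cylinder $P=\operatorname{Sym}(V\oplus\bar V\oplus\hat V)$, which contains $A'$ and has $\deg\bar v=\deg v+1$, $d\bar v=\hat v$. Let $h$ be the derivation with $hv=\bar v$, $h\bar v=h\hat v=0$. The derivation $\theta=dh+hd$ kills $\bar v$ and $\hat v$, and $\theta v=\hat v+h(dv)$. It is locally nilpotent by induction on degree. Put $v'=e^\theta v$.

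The element $v'-v-\hat v$ is a polynomial in the $w,\bar w,\hat w$ with $\deg w<\deg v$. So $P$ is freely generated by the $v,v',\bar v$. It is therefore a resolution of $A'$ over $A'\otimes A'$.

Let $J_i$ be the ideal generated by the $w,\hat w$ with $\deg w<i$. Minimality gives $h(dv)\in J_{\deg v}$. Hence $\theta$ preserves each $J_i$, and
$$v'\equiv v+\hat v\pmod{J_{\deg v}}.$$
The algebra $\mathbb C\otimes^{\mathbf L}_{A'}L$ is obtained from $P$ by setting $v=0$ and $v'=\varphi(v)$. Take a generator $v$ of least degree with $\varphi(v)\ne0$. By induction, $J_{\deg v}$ maps to zero. Thus $d\bar v=\varphi(v)$ is invertible, and the algebra is acyclic. ∎

**(1.3) The Maurer–Cartan cone and gauges.** Put
$$Z=Z(A)=\operatorname{Spec}A/(A_{\rm odd},dA_{\rm odd}).$$
This is a cone with apex $B$, possibly of infinite type. A point $z$ of its fibre $Z_x$ is a dg-algebra map $\varphi_z:A(x)\to L$.

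A *gauge* on $X$ consists of a $C^\infty$ linear splitting $V_i\to A_i$ and a Hermitian metric on $V_i$, for every $i\ge1$, each defined on some neighbourhood of $B$. Gauges form a convex set. A gauge identifies $A(x)$ with $\operatorname{Sym}V(x)$. The linear part $\delta:V_{i+1}\to V_i$ of $d$, its transpose $\partial$ and the adjoint $\partial^*$ are then defined near $B$, for $i\ge1$.

Any $z=(z_2,z_4,\dots)$ with $z_{2i}\in\mathbf t^{2i}_x$ defines a character $\varphi_z$ of $A(x)$ killing the odd elements; here we set $u=1$. Define $s_{2i+1}(z)\in\mathbf t_x^{2i+1}$ by $\langle s_{2i+1}(z),v\rangle=\varphi_z(dv)$. Then $Z$ is the zero set of $s=(s_1,s_3,\dots)$. The component $s_1$ depends only on $x$ and cuts out $B$. For $i\ge1$,
$$s_{2i+1}(z)=\partial z_{2i}+(\text{a polynomial in }z_2,\dots,z_{2i-2}).\tag{1.3.1}$$

**(1.3.2) Lemma.** *If $s_{2j+1}(z)=0$ for all $j<i$, then $\partial s_{2i+1}(z)=0$.*

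**Proof.** For $v\in V_{2i+2}$ write $dv=\delta v+b$, with $b$ a polynomial in generators of degree at most $2i$. By hypothesis $\varphi_z$ kills the differentials of these generators. So $0=\varphi_z(d^2v)=\varphi_z(d\delta v)$. ∎

**(1.3.3) Definition.** The *Kuranishi cone* of a gauge is
$$\mathcal K=\{z\in Z:\ \partial^*z_{2i}=0\text{ for all }i\ge1\},$$
with the classical topology. It is stable under the $\mathbb C^*$-action giving $z_{2i}$ weight $i$.

**(1.3.4) Proposition.** *For $x\in B$ there is a decomposition $A(x)=A'\otimes\operatorname{Sym}(W\oplus dW)$ with $A'$ minimal and finitely generated, and $\dim W_{i+1}=\rho_i(x)$ for $i\ge1$. For any such decomposition and any gauge, restriction to $A'$ is a homeomorphism $\mathcal K_x\to Z(A')$.*

**Proof.** Let $W^g=(\ker\delta)^\perp\subset V_{\ge2}(x)$, lifted by the gauge. Lemma 1.2.1 applied to $W^g$ gives a decomposition. The condition $\partial^*z=0$ says that $\varphi_z$ kills $W^g$. Hence $\mathcal K_x=Z(A(x)/(W^g,dW^g))$. For any decomposition, the map $A'\to A(x)/(W^g,dW^g)$ is a quasiisomorphism on indecomposables. Both algebras are minimal, so it is an isomorphism. ∎

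**(1.4) Finite models.** Call $X$ *elementary* if $X^0$ is affine and $A$ is finitely generated. We then take the splittings in a gauge to be algebraic. Thus $s$ is an algebraic section of $F=\bigoplus\mathbf t^{2i+1}$ on the total space $M$ of $\bigoplus_{i\ge1}\mathbf t^{2i}$, with zero scheme $Z$.

Call $X$ *adapted* to $Y\subset B$ if it is elementary and all $\rho_{2i-1}$ vanish on $Y$. In this case $\mathcal K=Z$ over $Y$.

**(1.4.1) Proposition.** *Let $X^0$ be affine and $Y\subset B$ balanced. After replacing $X^0$ by an affine étale neighbourhood of $Y$, there is a smooth quasiisomorphism $q:X\to X'$ with $X'$ adapted to $Y$. Every finitely generated dg-bundle on $X$ is homotopy equivalent to the pullback of one on $X'$.*

**Proof.** Give $Y$ its reduced structure. Vector bundles on $Y$ extend to an affine étale neighbourhood [St, Tag 07M5], and maps between them lift by affineness. We shrink the neighbourhood finitely many times.

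Fix $m\ge\max(n,2)$. Over $Y$ choose a complement $U\subset V_m$ to $\delta V_{m+1}$, extend it, and lift it to $A_m$. After shrinking, it is a complement at every point of $B$. Let $A''$ be the dg-subalgebra generated by $A_{<m}$ and $U$. Then $A$ is free over $A''$, and the inclusion is a quasiisomorphism by the Whitehead theorem.

The maps $\delta:V''_{2i}\to V''_{2i-1}$ have locally constant rank on $Y$. Choose complements $W_{2i}$ to their kernels over $Y$, extend them, and lift them to $A''$. After shrinking, Lemma 1.2.1 applies to $W=\bigoplus W_{2i}$. The resulting subalgebra $A'\subset A''$ defines $X'$.

The inclusion $A'\subset A$ is a trivial cofibration, so it has a retraction $A\to A'$, which is a quasiisomorphism. For a dg-bundle $E$ put $E'=E\otimes_AA'$. Then $E$ and $q^*E'$ have the same image under the derived equivalence $-\otimes_AA'$. Both are cofibrant, so they are homotopy equivalent. ∎

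## 2. The virtual fundamental class

**(2.1) Reminder on localized Euler classes.** Let $\sigma$ be a continuous section of a complex vector bundle $F$ on an oriented manifold $M$. Capping $[M]$ with the pullback of the Thom class gives
$$e(\sigma)\in H^{BM}_{\dim_{\mathbb R}M-2\operatorname{rk}F}(\sigma^{-1}(0)).$$
This class depends only on a neighbourhood of the zero set, and has the following properties.

* **(E1)** The classes at the two ends of a homotopy have the same image in the homology of its zero set in $M\times[0,1]$.
* **(E2)** If $\sigma=\sigma'\oplus\sigma''$ with $\sigma''$ smooth and transverse to zero, then $e(\sigma)=e(\sigma'|_{\sigma''=0})$.
* **(E3)** For algebraic data, $e(\sigma)$ is the homology class of the localized top Chern class [F, 14.1 and 19.2].

**(2.2) The construction.** Fix a gauge and an integer $l\ge2$ with $2l>n$. Over $B$ the image of $\partial$ in $\mathbf t^{2l}$ is a subbundle. Extend it to a $C^\infty$ subbundle $I$ on a neighbourhood $U$ of $B$; one can take the sum of the eigenspaces of $\partial\partial^*$ for the $\rho_{2l-1}$ largest eigenvalues. Put
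$$M=\operatorname{Tot}_U(\mathbf t^2\oplus\mathbf t^4\oplus\dots\oplus\mathbf t^{2l-2}\oplus I),\qquad F=\mathbf t^1\oplus\mathbf t^3\oplus\dots\oplus\mathbf t^{2l-1}.$$
Then $\dim_{\mathbb R}M-2\operatorname{rk}F=2r$. Define a section $\sigma$ of $F$ on $M$ by
$$\sigma_{2i+1}(z)=s_{2i+1}(z)+\partial^*z_{2i+2},\qquad 0\le i<l.$$

**(2.2.1) Proposition.** *The map $z\mapsto(z_2,\dots,z_{2l-2},0)$ is a homeomorphism $\mathcal K\to\sigma^{-1}(0)$. The class $e(\sigma)\in H^{BM}_{2r}(\mathcal K)$ is independent of $l$ and $I$.*

**Proof.** Suppose that $\sigma(z)=0$ and that $s_{2j+1}(z)=0$ for $j<i$. By Lemma 1.3.2 the two summands of $\sigma_{2i+1}(z)$ are orthogonal, so both vanish. By induction this holds for all $i<l$. In particular $z$ lies over $B$, where $\partial^*$ is injective on $I$, so $z_{2l}=0$.

For $i\ge l$, exactness shows that over $B$ the map $\partial$ carries $\ker\partial^*\subset\mathbf t^{2i}$ isomorphically onto $\ker\partial\subset\mathbf t^{2i+1}$. By (1.3.1) and Lemma 1.3.2, the equations $s_{2i+1}=0$, $\partial^*z_{2i}=0$ then have a unique solution $z_{2i}$, continuous in the lower components. This proves the first assertion.

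For the second it suffices to compare $(l,I)$ with $(l+1,I')$, for arbitrary extensions $I$ and $I'$. The latter has new variables $(y,y')\in I^\perp\oplus I'$ and one new component $\sigma_{2l+1}$. This component is affine in $(y,y')$, with linear part $\partial y+\partial^*y'$, which is invertible near $B$. So it cuts out a graph over the old $M$, transversally and with the same orientation.

On this graph the remaining components equal the old $\sigma$, except for a term $\partial^*y$ in $\sigma_{2l-1}$. This term vanishes over $B$. Since $l\ge2$, the component $\sigma_1$ is unchanged, and it vanishes only over $B$. Scaling the extra term to zero therefore does not move the zero set. Apply (E2) and (E1). ∎

**(2.2.2) Definition.** The *virtual fundamental class* of $X$ is $[X]^{\rm vir}=e(\sigma)\in H^{BM}_{2r}(\mathcal K;\mathbb Z)$.

The construction visibly commutes with pullback along a smooth map to $X^0$.

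**(2.2.3) Proposition.** *If $X$ is elementary, the image of $[X]^{\rm vir}$ in $H_{2r}^{BM}(Z)$ is $e(s)$.*

**Proof.** Take $l$ so large that $\mathbf t^i=0$ for $i\ge2l$. By the orthogonality argument above, the zeros of $s+\lambda\partial^*$ lie in $Z$ for all $\lambda\in[0,1]$. Apply (E1). ∎

**(2.3) Invariance.**

**(2.3.1) Theorem.** *Let $X$ be any dg-manifold of finite amplitude.*

*(a) The groups $H^{BM}_\bullet(\mathcal K)$ for different gauges are canonically isomorphic, and these isomorphisms preserve $[X]^{\rm vir}$.*

*(b) A quasiisomorphism $X\to X'$ induces an isomorphism of these groups carrying $[X]^{\rm vir}$ to $[X']^{\rm vir}$.*

*(c) Let $X^0\to T$ be a smooth morphism to a smooth variety, and let $X_t$ be the restriction of $X$ to the fibre over $t$. Then $\mathcal K(X_t)$ is the fibre of $\mathcal K(X)$, and $[X_t]^{\rm vir}=t^![X]^{\rm vir}$.*

*(d) If $X$ is a $[0,1]$-manifold, then $\mathcal K=B$, and $[X]^{\rm vir}$ is the homology class of the virtual class of [BF], [CK2].*

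**Proof.** (a) Take a family of gauges parametrized by a simplex $\Delta$. Let $\mathcal K_\Delta\subset Z\times\Delta$ be the union of their cones, with projection $\pi$ to $B$. The isomorphism in the proof of Proposition 1.3.4 depends continuously on the gauge. So over $x\in B$ the inclusion $\mathcal K_t\subset\mathcal K_\Delta$ is
$$Z(A')\times\{t\}\subset Z(A')\times\Delta.$$
By base change, $R\pi_!\mathbb Z_{\mathcal K_\Delta}\to R\pi_!\mathbb Z_{\mathcal K_t}$ is an isomorphism. The inclusion therefore induces an isomorphism on compactly supported cohomology, and by duality on $H^{BM}_\bullet$. Segments give the required isomorphisms, and triangles show that they are transitive and independent of the path. They preserve the class by (E1).

(b) First let $q:\widetilde X\to X$ be a smooth quasiisomorphism, and fix a gauge on $X$. Put $Q_0=\Omega^1_{\widetilde X^0/X^0}$ and $Q_i=\widetilde V_i/q^*V_i$. Over $B$ these bundles form an exact complex. For $i\ge1$ extend the image of $Q_i\to Q_{i-1}$ to a $C^\infty$ subbundle $W_i\subset Q_{i-1}$ near $B$. Using a partition of unity, choose maps $W_i\to\widetilde A_i$ which over $B$ split the surjections $\widetilde A_i\to Q_i\to W_i$.

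Near $B$, the bundle $q^*V_i\oplus W_i\oplus dW_{i+1}$ is a lifting of $\widetilde V_i$. Use it as a gauge, with orthogonal summands and the given metric on the first. Take $\widetilde I=q^*I\oplus W_{2l}^*$. Then
$$\widetilde\sigma=\sigma\oplus\sigma'\oplus\sigma''.$$
Here $\sigma'$ is the linear isomorphism $\partial+\partial^*$ from the new fibre coordinates onto the new summands of $\widetilde F$ other than $W_1^*$, and $\sigma''$ is the section $d|_{W_1}$ of $W_1^*$.

Along $B$ the derivative of $\sigma''$ is complex linear, and it is invertible on the tangent spaces to the fibres of $q$. So near $B$ the zero set of $\sigma''$ is a submanifold, which $q$ maps diffeomorphically and with the right orientation onto a neighbourhood of $B$ in $X^0$. By (E2),
$$Z(\widetilde A)\to Z(A)\ \text{ restricts to a homeomorphism }\ \widetilde{\mathcal K}\to\mathcal K\ \text{ preserving virtual classes.}\tag{2.3.2}$$
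Any two sets of choices are joined by a path, so by (a) the resulting isomorphism $q_*$ does not depend on them. It is compatible with composition.

For a general quasiisomorphism, factor its graph as $X\to\widetilde X\to X\times X'$, a quasiisomorphism followed by a smooth morphism. The projections $q,q'$ from $\widetilde X$ are smooth quasiisomorphisms, and we take $q'_*q_*^{-1}$. Two factorizations give the same result: factoring the map from $X$ to their fibre product over $X\times X'$ yields a third which dominates both.

(c) The map $M\to T$ is a submersion, and the data $(M,F,\sigma)$ for $X_t$ are the fibre of those for $X$.

(d) The minimal algebras in Proposition 1.3.4 are generated in degree 1, so $\mathcal K=B$. Also $B$ is balanced. Both classes commute with smooth pullback and with quasiisomorphisms. By Jouanolou's lemma [J], there is an affine bundle over $X^0$ with affine total space, and pullback to it is bijective on homology. By Proposition 1.4.1 we may thus assume that $X$ is adapted to $B$.

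Now $\partial:\mathbf t^{2i}\to\mathbf t^{2i+1}$ is invertible near $B$ for $i\ge1$. By (1.3.1), the components $s_3,s_5,\dots$ cut out the zero section of $M$ transversally there. Hence $[X]^{\rm vir}=e(s)=e(s_1)$. By (E3) this is the intersection of the normal cone of $B$ in $X^0$ with the zero section of $\mathbf t^1$, which is Definition 3.2.5 of [CK2]. ∎

**(2.4) Localization.** Suppose a torus $G$ acts on $X$. Choose the gauge, $U$ and $I$ invariant under its maximal compact subgroup. Then $e(\sigma)$ is an equivariant class, and the fixed locus of $\mathcal K$ is $i:\mathcal K(X^G)\hookrightarrow\mathcal K$. Let $\nu$ be the moving part of $\mathbf t$.

**(2.4.1) Proposition.** *In localized equivariant homology, $[X]^{\rm vir}=i_*\big([X^G]^{\rm vir}/e(\nu)\big)$.*

**Proof.** We argue as in the basic case of [GP]. The fixed parts of $M$, $F$ and $\sigma$ are the data for $X^G$. Let $N$ be the normal bundle of $M^{\rm fix}$, so that $\nu=N-F^{\rm mov}$. The usual localization formula expresses $[M]$ as the image of $[M^{\rm fix}]/e(N)$. On $M^{\rm fix}$ the section $\sigma$ takes values in $F^{\rm fix}$. Capping with the pullback of the Thom class therefore gives $e(\sigma^{\rm fix})\,e(F^{\rm mov})/e(N)$. ∎

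## 3. Symbols and finiteness of cohomology

**(3.1) The symbol.** Let $E$ be a finitely generated dg-bundle, that is, a dg-module which is locally free of finite rank as a graded $A$-module. Its *symbol* is $\widehat E=E\otimes_A\mathcal O_Z$, regarded as a $\mathbb Z/2$-graded complex of vector bundles on $Z$. Let $\Sigma=\Sigma(E)\subset Z$ be the closed cone where it is not fibrewise exact, and put $Y(E)=\Sigma\cap B$. Being a closed cone, $\Sigma$ lies over $Y(E)$. By Nakayama's lemma $\underline H(E)$ is supported on $Y(E)$.

Fix a graded quasicoherent $\mathcal O_B$-subalgebra $R\subset\underline H^{\rm even}(A)$ of finite type, and put $\Pi=\operatorname{Spec}R$. The choice $R=\mathcal O_B$ is always available, and coherence over it means boundedness. Even cycles give functions on $Z$ and boundaries give zero. We thus get a map of cones $p:Z\to\Pi$.

**(3.1.1) Definition.** $E$ is *elliptic over $\Pi$* if $p:\Sigma\cap\mathcal K\to\Pi$ is proper. By homogeneity, this is equivalent to $\Sigma\cap\mathcal K\cap p^{-1}(B)\subset B$.

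**(3.1.2) Lemma.** *Let $A'\subset A(x)$ be as in Proposition 1.3.4. For $z\in Z_x$, the point $p(z)$ and the cohomology of $\widehat E_z$ depend only on $\varphi_z|_{A'}$.*

**Proof.** The inclusion $A'\subset A(x)$ is a quasiisomorphism. This gives the claim about $p(z)$. It also shows that the 2-periodic complex $\widehat E_z=E(x)\otimes_{A(x)}L$ computes $E(x)\otimes^{\mathbf L}_{A'}L$. ∎

Thus ellipticity does not depend on the gauge. By (2.3.2) it is unchanged by pullback along a smooth quasiisomorphism.

**(3.2) The odd spectral sequence.** Let $X$ be elementary. Let $\mathcal H_j$ be the homology sheaves of the Koszul complex $(\Lambda^\bullet F^*,s)$ on $M$. They are coherent on $Z$. Put $[\mathcal H]=\sum(-1)^j[\mathcal H_j]$.

Brackets around cohomology always denote the even part minus the odd part. For a $\mathbb Z/2$-graded complex $G$ of vector bundles on $Z$, exact off $\Sigma$, the long exact sequence shows that
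$$G\cap[\mathcal F]=[\underline H(G\otimes\mathcal F)]$$
defines a homomorphism $K_\circ(Z)\to K_\circ(\Sigma)$. It does not enlarge supports, so it preserves the dimension filtration.

**(3.2.1) Proposition.** *Suppose $X$ is elementary and $\Sigma\cap p^{-1}(B)\subset B$. Then $p:\Sigma\to\Pi$ is finite, $\underline H(E)$ is coherent on $\Pi$, and*
$$[\underline H(E)]=p_*\big(\widehat E\cap[\mathcal H]\big).$$

**Proof.** Finiteness of $p$ follows from the graded Nakayama lemma.

Let $J\subset A$ be the ideal generated by the odd elements. It is nilpotent, and $dJ^j\subset J^{j-1}$. Filter $E$ by the subcomplexes $\Phi^k$ with $\Phi^k_m=(J^{k+m}E)_m$, where $J^j=A$ for $j\le0$. This filtration is finite in each degree. The zeroth page of its spectral sequence is
$$\bigoplus_jJ^jE/J^{j+1}E=\Lambda^\bullet F^*\otimes_{\mathcal O_M}E/JE,$$
with the Koszul differential. So the first page is $\bigoplus_j\mathcal H_j\otimes\widehat E$.

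Let $a\in J^j$ have the parity of $j$ and represent a Koszul cycle. Then $da\in J^j$, and for reasons of parity $da\in J^{j+1}$. Hence $d(ae)\equiv(-1)^ja\,de$ modulo $J^{j+1}E$. The second page is therefore $\bigoplus_j\underline H(\mathcal H_j\otimes\widehat E)$. It is coherent on $Z$ and supported on $\Sigma$, so it is finite over $R$.

Multiplication by an even cycle of $A$ acts on the spectral sequence. On the first page it acts through $\mathcal O_Z$, so boundaries act by zero from there on. All later pages are thus $R$-modules with odd $R$-linear differentials. The $k$th differential raises $j$ by $k-1$, so it vanishes for large $k$. The last page is the associated graded module of a finite filtration of $\underline H(E)$ by $R$-submodules. This proves coherence. Passing to cohomology with respect to an odd differential preserves the class in $K_\circ$, and the formula follows. ∎

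**(3.3) The finiteness criterion.**

**(3.3.1) Theorem.** *Let $X$ have finite amplitude. Then $\underline H(E)$ is coherent on $\Pi$ if and only if $E$ is elliptic over $\Pi$. In that case $Y(E)$ is balanced.*

**Proof.** Suppose $\underline H(E)$ is coherent. Near $x\in B$ choose cycles $a_1,\dots,a_m$ of positive even degree which generate $R$. Let $E'=E\otimes_AA[\eta_1,\dots,\eta_m]$, with $d\eta_j=a_j$. This is an iterated cone, so its cohomology is finite over $R$. It is killed by the $a_j$, hence bounded. Since $X^0$ is smooth, $E'(x)$ has finite-dimensional cohomology.

By Proposition 1.3.4 and Lemma 1.2.2, $\widehat E'_z$ is exact for every $z\in\mathcal K_x\setminus\{x\}$. If $p(z)\in B$, the $a_j$ vanish at $z$, and $\widehat E'_z$ is a direct sum of shifts of $\widehat E_z$. So $E$ is elliptic.

Conversely, let $E$ be elliptic. Both remaining assertions are étale local. By Proposition 1.4.1 we may assume that $X$ is adapted to a given point $x$. Then $Z_x=\mathcal K_x$, so the algebraic cone $\Sigma\cap p^{-1}(B)$ has no point over $x$ outside the apex. Its projectivization is proper over $B$. After shrinking we therefore have $\Sigma\cap p^{-1}(B)\subset B$, and Proposition 3.2.1 gives coherence.

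Suppose that $\rho_{2i-1}(y)\ne0$ at some $y\in Y(E)$. In the decomposition $A(y)=A'\otimes\operatorname{Sym}(W\oplus dW)$ we then have $W_{2i}\ne0$. Hence there is a point $z\in Z_y$, $z\ne y$, which restricts to the augmentation of $A'$. By Lemma 3.1.2 it lies in $\Sigma\cap p^{-1}(B)$, a contradiction. So all $\rho_{2i-1}$ vanish on $Y(E)$ near $x$. ∎

Taking $E=A$, so that $\Sigma=Z$, we obtain the exact form of the boundedness theorem [CK2, 2.2.2].

**(3.3.2) Corollary.** *$X$ is bounded if and only if $\mathcal K=B$. If $\underline H(\mathcal O_X^\bullet)$ is finitely generated over $\mathcal O_B$, then $B$ is balanced.*

**(3.4) Existence of elliptic bundles.** Even when $\underline H(\mathcal O_X^\bullet)$ is not finitely generated, elliptic bundles exist near every point.

**(3.4.1) Proposition.** *Every $x\in B$ has an étale neighbourhood carrying a finitely generated dg-bundle $E$ with bounded cohomology and $Y(E)=\{x\}$.*

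**Proof.** We may assume that $X$ is adapted to $x$. Let $P$ be a minimal free resolution of the residue field over $A\otimes\mathcal O_{X^0,x}$. Its differential vanishes at $x$. By Lemma 1.2.2 it is exact at every other point of $Z_x$, so its differential is nonzero there. As $Z_x$ is Noetherian, finitely many matrix entries already cut out $\{x\}$. Let $P'$ be a finitely generated skeleton of $P$ involving these entries, extended to a neighbourhood of $x$. Let $(a|b)$ be its rank.

The cohomology of $\widehat P'$ has dimension $(a|b)$ at $x$, and $(a-j|b-j)$ with $j\ge1$ at the other points of $Z_x$. The Schur functor $S_\lambda$ is nonzero on $\mathbb C^{k|m}$ exactly when $\lambda_{k+1}\le m$ [BR]. Take the partition $\lambda$ with $a$ parts equal to $b$. Let $E$ be the tensor product of $S_\lambda P'$ with the Koszul complex of local coordinates at $x$. Then $\Sigma(E)=\{x\}$, and Theorem 3.3.1 applies. ∎

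## 4. A Riemann–Roch theorem in arbitrary amplitude

**(4.1) Reminder on Riemann–Roch.** Let $\tau:K_\circ\to H^{BM}_\bullet(-;\mathbb Q)$ be the Riemann–Roch map [BFM], [F, Ch. 18]. It commutes with proper direct images. For smooth $h$ it satisfies $\tau h^*=\operatorname{Td}(T_h)\,h^*\tau$.

A $\mathbb Z/2$-graded complex $G$ of vector bundles on $Z$, exact off $\Sigma$, defines a relative topological K-class by means of $d+d^*$. We write $\operatorname{ch}(G)\in H^\bullet(Z,Z\setminus\Sigma;\mathbb Q)$ for its Chern character. Cap product with it takes values in $H^{BM}_\bullet(\Sigma;\mathbb Q)$. If $Z$ is smooth and $G$ is a finite $\mathbb Z$-graded complex, then
$$\tau_\Sigma[\underline H(G)]=\operatorname{ch}(G)\operatorname{Td}(T_Z)\cap[Z].\tag{4.1.1}$$

If $h$ is a torsor under a vector bundle of rank $e$, then $h^*$ is bijective on $K_\circ$, on Chow groups and on $H^{BM}_\bullet$. Since the Chow group $A_j$ surjects onto $F_j/F_{j-1}$, induction shows that $h^*$ carries $F_j$ onto $F_{j+e}$.

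Finally, let $X$ be elementary. Theorems 3.3 and 4.2.3 of [CK2], applied to the $[0,1]$-manifold $(M,\Lambda^\bullet F^*,s)$, give
$$[\mathcal H]\in F_rK_\circ(Z),\qquad\tau_Z[\mathcal H]=\operatorname{Td}(\mathbf t)\cap e(s).\tag{4.1.2}$$
Here we have used that $T_M-F$ is the pullback of the class of $\mathbf t$.

**(4.2) Periodic complexes.** The next lemma has an analogue in Chow groups [C]. We prove the topological form that we need.

**(4.2.1) Lemma.** *Let $G=(G^+\rightleftarrows G^-)$ be a complex of vector bundles on a quasiprojective scheme $Z$, exact off a closed subset $\Sigma$. Then $\tau_\Sigma(G\cap\xi)=\operatorname{ch}(G)\cap\tau_Z(\xi)$ for all $\xi\in K_\circ(Z)$.*

**Proof.** Both sides commute with proper direct images, by the projection formula. By resolution of singularities and induction on the dimension of the support, we may assume that $Z$ is smooth and irreducible and that $\xi=[\mathcal O_Z]$. We may also blow $Z$ up further. If $\Sigma=Z$, both sides equal $\operatorname{ch}(G^+-G^-)\operatorname{Td}(T_Z)\cap[Z]$.

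Otherwise, after blowing up, the generic kernels of the differentials extend to subbundles $N^\pm\subset G^\pm$. The induced maps $G^\pm/N^\pm\to N^\mp$ are isomorphisms off $\Sigma$, and their cokernels are the cohomology sheaves of $G$. Topologically, $G$ is the direct sum of these two complexes of length two. Apply (4.1.1) to each. ∎

**(4.3) The main formula.**

**(4.3.1) Theorem.** *Let $X$ be any dg-manifold of finite amplitude and virtual dimension $r$. Let $E$ be a finitely generated dg-bundle whose cohomology is coherent on $\Pi$. Then $[\underline H(E)]\in F_rK_\circ(\Pi)$, and*
$$\tau_\Pi[\underline H(E)]=p_*\big(\operatorname{ch}(\widehat E)\operatorname{Td}(\mathbf t)\cap[X]^{\rm vir}\big)\quad\text{in }H^{BM}_\bullet(\Pi;\mathbb Q).$$

**Proof.** The cap product lies in the homology of $\Sigma\cap\mathcal K$. By Theorem 3.3.1, $p$ is proper on this set, and $Y=Y(E)$ is balanced. Both sides are defined on the part $\Pi_Y$ of $\Pi$ over $Y$. We prove both assertions there.

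The right side does not depend on the gauge. Indeed, for a segment $\Delta$ of gauges the map $\Sigma\cap\mathcal K_\Delta\to\Pi$ is proper by homogeneity, and (E1) applies. Further, the two assertions are unaffected by the following operations.

* Pullback along an affine bundle over $X^0$, by (4.1).
* Passage to an étale neighbourhood of $Y$, which changes neither $\Pi_Y$ nor a small classical neighbourhood of $Y$.
* Replacement of $E$ by a homotopy equivalent bundle.
* Pullback along a smooth quasiisomorphism, by (2.3.2).

By Jouanolou's lemma and Proposition 1.4.1, we may therefore assume that $X$ is adapted to $Y$.

Now $\mathcal K=Z$ over $Y$, so $\Sigma\subset\mathcal K$. Ellipticity gives $\Sigma\cap p^{-1}(B)\subset B$. By Proposition 3.2.1, whose proof takes place in $K_\circ(\Pi_Y)$,
$$[\underline H(E)]=p_*(\widehat E\cap[\mathcal H]).$$
Both $p_*$ and $\widehat E\cap-$ preserve $F_r$, so the first assertion follows from (4.1.2). By Lemma 4.2.1 and (4.1.2),
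$$\tau[\underline H(E)]=p_*\big(\operatorname{ch}(\widehat E)\operatorname{Td}(\mathbf t)\cap e(s)\big).$$
By Proposition 2.2.3, $e(s)$ is the direct image of $[X]^{\rm vir}$ under $\mathcal K\subset Z$. The projection formula completes the proof. ∎

**(4.3.2) Corollary.** *If $\underline H(E)$ is bounded and has projective support, then $\operatorname{ch}(\widehat E)$ has compact support on $\mathcal K$, and*
$$\chi\big(\pi_0(X),\underline H(E)\big)=\int_{[X]^{\rm vir}}\operatorname{ch}(\widehat E)\operatorname{Td}(\mathbf t).$$
*In particular this Euler characteristic vanishes if $r<0$.*

**Proof.** Take $\Pi=B$, and take degrees in the identity just proved on $Y$. ∎

**(4.3.3) Remark.** For $E=\mathcal O_X^\bullet$ the proof does not need Lemma 4.2.1, and (4.1.2) and the reductions hold in Chow groups. So whenever the recipe of [CK2, (0.3)] is defined, it produces an algebraic class representing $p_*[X]^{\rm vir}$ rationally.

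## 5. Examples and counterexamples

**(5.1) No class on the moduli space itself.** Some enlargement of $\pi_0(X)$ is unavoidable.

**(5.1.1) Proposition.** *There is no assignment of classes in $H^{BM}_{2r}(\pi_0(X);\mathbb Q)$ to all $[0,2]$-manifolds which is invariant under quasiisomorphisms, commutes with Gysin maps to fibres, and gives the usual class for a point.*

**Proof.** Consider $\mathbb C[c][\xi,y]$, with $\deg\xi=1$ and $\deg y=2$, and the two differentials
$$d'\xi=0,\quad d'y=c\xi;\qquad\qquad d''\xi=c,\quad d''y=0.$$
In both cases $\pi_0$ is proper over the $c$-line and the fibres have virtual dimension 0. So the degree of the class of a fibre would be independent of $c$. The two fibres at $c=0$ coincide. At $c=1$ the first is quasiisomorphic to a point, while the second has empty $\pi_0$. ∎

**(5.2) A jump in the higher obstructions.** Let $X^0=C$ be a smooth projective curve and $D$ a nonempty reduced divisor with local equation $c$. Take generators $\xi\in\mathcal O_C$ of degree 1 and $y\in\mathcal O_C(-D)$ of degree 2, with $d\xi=0$, $dy=c\xi$. Then $r=1$. The even cohomology is $\mathcal O_C$, and there is a copy of $\mathcal O_D$ in every positive odd degree. So the odd cohomology is not coherent.

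Locally $\sigma=\bar c\,z_2$ up to a positive factor. Thus $\mathcal K$ is the union of $C$ and the lines $\mathbb C_a$ over the points $a\in D$, and
$$[X]^{\rm vir}=[C]-\sum_{a\in D}[\mathbb C_a].$$
This class does not come from $\pi_0(X)=\operatorname{Spec}\underline H^{\rm even}(\mathcal O_X^\bullet)$.

**(5.3) Riemann–Roch without finite generation.** Let $\mathcal L$ be a line bundle on $C$. Take generators $\xi\in\mathcal L$, $y\in\mathcal O_C$, $w\in\mathcal L$ of degrees $1,2,4$, with $d\xi=dy=0$ and $dw=y\xi$. The even cohomology is $\mathcal O_C[y]$. The odd cohomology is $\bigoplus_{j\ge1}\mathcal L^j$ and is killed by $y$, so again it is not coherent. Here $\mathcal K$ is the total space of $\mathcal O_C\oplus\mathcal L^*$, and $[X]^{\rm vir}=c_1(\mathcal L^*)\cap[\mathcal K]$.

Let $E=A[\eta,\zeta]$, with $d\eta=y$ and $d\zeta=w-\eta\xi$. By Lemma 1.2.1 its cohomology is $\mathcal O_C\oplus\mathcal L[1]$, with Euler characteristic $-\deg\mathcal L$. Its symbol is the Koszul complex of the zero section of $\mathcal K$. The integral in Corollary 4.3.2 is therefore $\deg\mathcal L^*$, as it should be.

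**(5.4) Quot schemes.** The derived Quot schemes of a smooth projective variety are represented by dg-manifolds [CK1], [BKS]. At a quotient $Q$ with kernel $N$ their tangent cohomology is $\operatorname{Ext}^i(N,Q)$. They therefore have finite amplitude, and all of them carry the virtual class of §2.

Consider length 2 quotients of $\mathcal O^{\oplus2}$ on $\mathbb P^3$. Here $r=4$, and $\operatorname{Ext}^i(N,Q)=\operatorname{Ext}^{i+1}(Q,Q)$ for $i\ge1$. By Serre duality $h^2=\dim\operatorname{End}(Q)$ and $h^3=0$. In the connected family $Q=\mathcal O_a\oplus\mathcal O_b$, the number $h^2-h^3$ equals 2 for $a\ne b$ and 4 for $a=b$. By Corollary 3.3.2, the cohomology of the structure sheaf is not finitely generated. The virtual class lies in $H_8^{BM}(\mathcal K)$, where $\mathcal K$ has fibre $\operatorname{Ext}^3(Q,Q)$ over $Q$.
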